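\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Db}{\mathsf{D^b}}
\newcommand{\tensor}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\thick}{\mathsf{thick}}

\begin{document}
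\baselineskip=15pt
\title{Bounded Bass numbers detect the Gorenstein property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\em Mathematics Subject Classification.} Primary 13D02; Secondary 13D07, 13D09, 13H10}
\thanks{{\em Key words and phrases.} Bass number, Betti number, Gorenstein ring, semidualizing complex, vanishing of Ext}

\begin{abstract}
We study how slowly the minimal injective resolution of a commutative Noetherian local ring can grow.
Our main result answers a question of Huneke: a local ring with bounded Bass numbers is Gorenstein.
In fact, the Bass numbers of every non-Gorenstein local ring tend to infinity, and so do the Betti numbers of every semidualizing complex that is not a shift of the ring.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

All rings in this paper are commutative and Noetherian, and modules are finitely generated.
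We fix a local ring $(R,\fm,k)$ and write $\Db(R)$ for the derived category of complexes whose total homology is finitely generated.
The \emph{Betti numbers} and \emph{Bass numbers} of $X\in\Db(R)$ are
$$
\beta_n(X)=\dim_k\Tor_n^R(k,X)\quad\text{and}\quad\mu^n(X)=\dim_k\Ext^n_R(k,X).
$$
A sequence $(a_n)$ \emph{grows exponentially} if there is $\alpha>1$ with $a_n\ge\alpha^n$ for $n\gg0$.
The ring $R$ is Gorenstein exactly when $\mu^n(R)=0$ for $n\gg0$, and Huneke asked whether much weaker conditions suffice; see \cite{CSV,JL,SW}.

\begin{ques}[Huneke]\label{huneke}
Let $R$ be a Cohen--Macaulay local ring.
\begin{enumerate}[\rm(1)]
\item If the Bass numbers $\mu^n(R)$ are bounded, must $R$ be Gorenstein?
\item If they are bounded by a polynomial in $n$, must $R$ be Gorenstein?
\item If $R$ is not Gorenstein, must they grow exponentially?
\end{enumerate}
\end{ques}

Positive answers are known for special classes of rings.
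Jorgensen and Leuschke \cite{JL} established exponential growth for several families of Cohen--Macaulay rings.
Christensen, Striuli and Veliche \cite{CSV} treated Golod rings, fiber products, Teter rings and rings with $\fm^3=0$, and Avramov \cite{Av3} treated rings of embedding codepth at most three.
Sather-Wagstaff \cite{SW} obtained polynomial lower bounds for rings with enough semidualizing complexes.
To our knowledge, part (1) has remained open even for Artinian rings.
We answer it in a stronger form, and without the Cohen--Macaulay hypothesis.

\begin{thm}\label{a}
If $R$ is a local ring that is not Gorenstein, then $\lim_{n\to\infty}\mu^n(R)=\infty$.
\end{thm}

\noindent
Parts (2) and (3) of Question \ref{huneke} are not settled here; see Remark \ref{limits}.

Recall from \cite{Ch2} that $C\in\Db(R)$ is \emph{semidualizing} if the homothety morphism $R\to\RHom_R(C,C)$ is an isomorphism.
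Dualizing complexes are semidualizing, and Theorem \ref{a} is a special case of the following.

\begin{thm}\label{b}
Let $C$ be a semidualizing complex.
Then either $C$ is isomorphic to a shift of $R$, or $\lim_{n\to\infty}\beta_n(C)=\infty$.
\end{thm}

Related results appear in the work of Celikbas, Dao and Takahashi \cite{CDT} on test modules.
They detect the Gorenstein property on a single module, using a dualizing complex to turn finiteness of injective dimension into finiteness of projective dimension \cite[3.2--3.4]{CDT}.
They also show that a module can be forced to have finite projective dimension by incompatible constraints on its Betti numbers \cite[4.1 and 4.2]{CDT}.
One such constraint is that complexities add under the tensor product of Tor-independent modules, which is a consequence of the K\"unneth formula.
A semidualizing complex comes with vanishing of Ext rather than of Tor, so this formula is unavailable.
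We will prove the following substitute.

\begin{thm}\label{c}
Let $M,N\in\Db(R)$ satisfy $\Ext_R^{\gg0}(M,N)=0$, and set $L=\RHom_R(M,N)$.
Assume that $\pd_RM=\infty$ and that $\beta_n(M)$ does not tend to infinity.
Then there are positive integers $c$ and $w$ such that
$$
\sum_{a\le i}\beta_a(N)\le c\sum_{|a-i|\le w}\bigl(\beta_a(N)+\beta_a(L)\bigr)\quad\text{for all integers }i.
$$
\end{thm}

\noindent
When $M=N$ is semidualizing, we have $L\simeq R$, and the inequality forces exponential growth on a sequence that was assumed to have a bounded subsequence.

A module with bounded Betti numbers need not have an eventually periodic resolution \cite{GP}, so Theorem \ref{c} cannot be proved by comparing isomorphic syzygies.
We use instead the quasi-compactness of a parameter space.
This also applies to a question of Ramras \cite{Ra}, who asked whether a Betti sequence must be eventually constant or tend to infinity; see also \cite[\S4.3]{Av}.
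We obtain the dichotomy with ``bounded'' in place of ``eventually constant''.

\begin{thm}\label{d}
For each $X\in\Db(R)$, the Betti numbers of $X$ are either bounded or tend to infinity.
The same holds for the Bass numbers of $X$.
\end{thm}

Section 2 establishes the compactness statement (Proposition \ref{compact}) and the first half of Theorem \ref{d} (Theorem \ref{dichotomy}).
Section 3 proves Theorem \ref{c}.
Section 4 deduces Theorem \ref{b} (Theorem \ref{semidual}), then Theorem \ref{a} and the second half of Theorem \ref{d}, and gives two further applications.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Basic properties of Betti numbers in families}

In this section we show that Betti numbers are upper semicontinuous, for a Noetherian topology, on families of complexes of limited size.
Arguments of this type are classical for finite-dimensional algebras; see for instance Schofield \cite{Sc}.
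Nasseh and Sather-Wagstaff \cite{NS} brought varieties of modules to bear on semidualizing modules by passing to a Koszul complex, and we make a similar reduction.
In mixed characteristic we use Witt coordinates, in the manner of Greenberg \cite{Gr}.

Complexes are indexed homologically, $\Sigma$ is the shift functor, and $\ell$ denotes length.
We write $\inf X$ and $\sup X$ for the infimum and the supremum of $\{j\mid\Ho_j(X)\ne0\}$.
The following standard facts will be used freely.

\begin{rmk}\label{facts}
(1) Each $X\in\Db(R)$ has a minimal free resolution $F$, with $\rank F_j=\beta_j(X)$ and $F_j=0$ for $j<\inf X$.
For $n\ge\sup X$ we put $\Omega^nX=\coker(F_{n+1}\to F_n)$.
The quotient complex $F_{\ge n}$ is the $n$-fold shift of the minimal free resolution of this module.
Hence $\beta_j(\Omega^nX)=\beta_{n+j}(X)$ for $j\ge0$, and if $\pd_RX=\infty$, then $\beta_n(X)\ge1$ for all $n\ge\sup X$.\\
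(2) For $X,Y\in\Db(R)$ one has $\dim_k\Ho_i(k\tensor_RX\tensor_RY)=\sum_j\beta_j(X)\beta_{i-j}(Y)$.
If $P$ is a bounded complex of free modules with $\partial P\subseteq\fm P$, then $\Hom_R(P,Y)\cong\Hom_R(P,R)\otimes_RY$, and therefore
$$
\beta_i(\Hom_R(P,Y))=\sum_j(\rank P_j)\,\beta_{i+j}(Y).
$$
(3) There is a flat local homomorphism $R\to R'$ such that $R'$ is complete, $\fm R'$ is its maximal ideal, and its residue field is perfect \cite[$0_{\rm III}$.10.3.1]{EGA}.
The functor $-\otimes_RR'$ preserves Betti numbers, Bass numbers, $\inf$ and $\sup$.
\end{rmk}

We first note that Betti numbers cannot drop too quickly.
Estimates of this kind go back to Ramras \cite{Ra}.

\begin{lem}\label{backward}
For each $X\in\Db(R)$ there is an integer $c\ge1$ such that $\beta_{n-1}(X)\le c\,\beta_n(X)$ for all $n\gg0$.
\end{lem}

\begin{proof}
Let $S$ be the quotient of $R$ by a maximal regular sequence in $\fm$.
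Then $\Soc S\ne0$.
As $\Soc S$ has finite length, Krull's intersection theorem gives an integer $h$ with $\Soc S\cap\fm^hS=0$.
Let $F$ be the minimal free resolution of $X$.
Since $\pd_RS<\infty$, we have $\Ho_{n-1}(F\otimes_RS)=0$ for $n\gg0$.
By minimality the submodule $F_{n-1}\otimes_R\Soc S$ of $F_{n-1}\otimes_RS$ consists of cycles, and hence, for such $n$, of boundaries.
It therefore embeds in the image of the map $F_n\otimes_RS/\fm^hS\to F_{n-1}\otimes_RS/\fm^hS$.
Comparing lengths gives $\beta_{n-1}(X)\le\ell(S/\fm^hS)\,\beta_n(X)$.
\end{proof}

From now on $x_1,\dots,x_e$ is a minimal generating set of $\fm$, and $K$ is the Koszul complex on it.
For $X\in\Db(R)$ we set
\begin{equation}\label{smooth}
b_i(X)=\beta_i(K\otimes_RX)=\sum_{j=0}^e\binom{e}{j}\beta_{i-j}(X).
\end{equation}

\begin{dfn}
A family $(Y_n)_{n\in\Lambda}$ of objects of $\Db(R)$ is \emph{limited} if there are integers $w,B\ge0$ such that, for every $n\in\Lambda$,
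$$
\Ho_j(Y_n)=0\ \text{ for }|j|>w\qquad\text{and}\qquad\beta_j(Y_n)\le B\ \text{ for }j\le w+e.
$$
\end{dfn}

\begin{lem}\label{models}
Let $(Y_n)_{n\in\Lambda}$ be a limited family, with $w$ and $B$ as above.
There is an integer $\lambda\ge1$ such that each $K\otimes_RY_n$ is isomorphic in $\Db(R)$ to a complex $X_n$ that is concentrated in degrees $-w,\dots,w+e$ and whose terms have total length at most $\lambda$.
\end{lem}

\begin{proof}
We recall an argument of Serre \cite[IV.A.3]{Se1}.
For $h\ge e$, let $J^h$ be the subcomplex of $K$ with $J^h_j=\fm^{h-j}K_j$.
The quotient $J^h/J^{h+1}$ is the part of internal degree $h$ of the Koszul complex of the associated graded ring of $R$, so it is exact for $h\gg0$.
For such $h$, every cycle of $J^h$ lies in $\partial J^h+J^{h'}$ for all $h'\ge h$, and hence in $\partial J^h$ by Krull's intersection theorem.
Thus $K\to K':=K/J^h$ is a quasi-isomorphism, and $K'$ is a complex of modules of finite length in degrees $0,\dots,e$.

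Let $F$ be the minimal free resolution of $Y_n$.
Then $K\otimes_RY_n\simeq K'\otimes_RF$.
The latter complex is zero in degrees below $-w$, and it has no homology in degrees above $w+e$.
Let $X_n$ be obtained from it by replacing the term in degree $w+e$ with its quotient by the boundaries, and the higher terms with zero.
Then $X_n\simeq K\otimes_RY_n$, and the total length of $X_n$ is at most $(2w+e+1)B\sum_j\ell(K'_j)$.
\end{proof}

\begin{prop}\label{compact}
Let $(Y_n)_{n\in\Lambda}$ be a limited family.
For integers $i$ and $s$, put
$$
U(i,s)=\{n\in\Lambda\mid b_i(Y_n)\le s\}.
$$
Then every collection of sets of this form has a finite subcollection with the same union.
\end{prop}

\begin{proof}
By Remark \ref{facts}(3) we may assume that $R$ is complete and $k$ is perfect.
Take $\lambda$ and $X_n$ as in Lemma \ref{models}, so that $b_i(Y_n)=\beta_i(X_n)$.
Note that $\fm^\lambda X_n=0$.

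If $k$ has characteristic $p>0$, let $V$ be the ring of Witt vectors of $k$ and put $\pi=p$.
If $k$ has characteristic zero, let $V=k[[\pi]]$.
In both cases $V$ is a discrete valuation ring with uniformizer $\pi$.
By Cohen's theorems \cite[28.3 and 29.2]{Ma} there is a local homomorphism $V\to R$ inducing the identity on $k$; in the second case we send $\pi$ to $0$.
An $R$-module of finite length has the same length over $V$.
Each element of $V$ is given by a sequence of coordinates in $k$, namely its Witt components or its coefficients, with the following properties \cite[II.6]{Se2}.
\begin{enumerate}[\rm(a)]
\item Each coordinate of a sum, difference or product is a polynomial in finitely many coordinates of the arguments.
\item Two elements are congruent modulo $\pi^t$ if and only if their first $t$ coordinates agree.
\end{enumerate}

There are only finitely many $V$-modules of length at most $\lambda$, up to isomorphism.
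It suffices to treat each part of a finite partition of $\Lambda$.
So we may assume that, for every $j$, the $V$-module $(X_n)_j$ is a fixed direct sum $W_j$ of modules $V/\pi^tV$ with $1\le t\le\lambda$.
The actions of $x_1,\dots,x_e$ on the $W_j$ and the differentials $W_j\to W_{j-1}$ of $X_n$ are $V$-linear.
Represent them by matrices over $V$, with respect to the standard generators.
As $\pi^\lambda W_j=0$, by (b) we can choose these matrices so that all coordinates of their entries after the first $\lambda$ are zero.
Listing the first $\lambda$ coordinates of all the entries, we get a point $z_n\in k^r$, where $r$ does not depend on $n$.
Conversely, each $z\in k^r$ determines a list of matrices over $V$ of these sizes.

Let $G$ be the minimal free resolution of $k$ over $R$.
The $V$-module
$$
T_i=(G\otimes_RX_n)_i=\textstyle\bigoplus_jW_j^{\oplus\beta_{i-j}(k)}
$$
does not depend on $n$.
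It is presented by a square diagonal matrix $\Delta_i$ whose diagonal entries are powers of $\pi$.
Each entry of the differential of $G$ is congruent modulo $\fm^\lambda$ to a polynomial in $x_1,\dots,x_e$ with coefficients in $V$.
Fix such polynomials, and an order of the factors in each of their monomials.
Substituting the matrices attached to $z$, and using the formula for the differential of a tensor product, we obtain matrices $\Phi_i(z)$ over $V$ such that $\Phi_i(z_n)$ represents the differential $T_i\to T_{i-1}$ of $G\otimes_RX_n$.
By (a), every coordinate of every entry of $\Phi_i(z)$ is a polynomial function of $z$.

Let $c_i(z)$ be the length of the cokernel of the block matrix $(\,\Phi_i(z)\mid\Delta_{i-1}\,)$.
It is finite, and it equals the least valuation of a maximal minor of this matrix.
By (a) and (b), the set $\{z\in k^r\mid c_i(z)\ge t\}$ is Zariski closed for each $t$.
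Since $c_i(z_n)$ is the length of the cokernel of $T_i\to T_{i-1}$, we have
$$
\beta_i(X_n)=\ell(\Ho_i(G\otimes_RX_n))=c_i(z_n)+c_{i+1}(z_n)-\ell(T_{i-1}).
$$
Therefore $U(i,s)$ is the inverse image, under the map $n\mapsto z_n$, of the Zariski open set
$$
\bigcup_{u+v=s+\ell(T_{i-1})}\{z\in k^r\mid c_i(z)\le u\text{ and }c_{i+1}(z)\le v\}.
$$
The Zariski topology on $k^r$ is Noetherian, so any union of open sets is a finite subunion.
\end{proof}

Here is a first application.

\begin{thm}\label{dichotomy}
Let $X\in\Db(R)$.
If $\beta_n(X)$ does not tend to infinity, then it is bounded.
\end{thm}

\begin{proof}
We may assume $X\not\simeq0$.
Let $c$ be as in Lemma \ref{backward}.
By \eqref{smooth} we have $b_n(X)\le(2c)^e\beta_n(X)$ for $n\gg0$.
Hence there is an integer $B$ for which the set
$$
\Lambda=\{n\ge\sup X\mid b_{n+e}(X)\le B\}
$$
is infinite.
For $n\in\Lambda$ and $0\le j\le e$ we have $\beta_j(\Omega^nX)=\beta_{n+j}(X)\le B$.
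So the family of modules $(\Omega^nX)_{n\in\Lambda}$ is limited, with $w=0$.
Moreover $b_i(\Omega^nX)=b_{n+i}(X)$ for $i\ge e$.
Thus, for each $g\ge1$,
$$
U(g+e,B)=\{n\in\Lambda\mid n+g\in\Lambda\}.
$$
These sets cover $\Lambda$, because $\Lambda$ is infinite.
By Proposition \ref{compact}, those with $g\le g_0$ already cover $\Lambda$, for some $g_0$.
In other words, consecutive elements of $\Lambda$ differ by at most $g_0$.
Given $m\gg0$, choose $n\in\Lambda$ with $m\le n\le m+g_0$.
Then $\beta_m(X)\le c^{g_0}\beta_n(X)\le c^{g_0}B$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Growth forced by the vanishing of Ext}

In this section we prove Theorem \ref{c}.
We estimate the $i$th Betti number of $\RHom_R(\Omega^nM,N)$ in two ways.
When $n$ is large compared to $i$, it is at least the sum of all the Betti numbers of $N$ up to degree $i$.
When $n$ is fixed, it is controlled by a fixed number of Betti numbers of $N$ and $L$.
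Compactness provides one value of $n$ for which both estimates are valid for all $i$.

\begin{proof}[Proof of Theorem \ref{c}]
We may assume $N\not\simeq0$.
Shifting $M$ only shifts $L$, which can be absorbed by enlarging $w$, so we may also assume $\inf M=0$.
By Theorem \ref{dichotomy} there is $B\ge1$ with $\beta_j(M)\le B$ for all $j$.
Put
$$
S_i=\sum_{a\le i}\beta_a(N),\qquad\Lambda=\{n\mid n>\sup M\},\qquad Y_n=\RHom_R(\Omega^nM,N)\ \ (n\in\Lambda).
$$

Let $F$ be the minimal free resolution of $M$, and put $Z_n=\Hom_R(F_{<n},N)$.
Applying $\Hom_R(-,N)$ to the degreewise split exact sequence $0\to F_{<n}\to F\to F_{\ge n}\to0$ gives an exact triangle $\Sigma^{-n}Y_n\to L\to Z_n\to$.
After rotating and shifting, it becomes
\begin{equation}\label{triangle}
\Sigma^{n-1}Z_n\to Y_n\to\Sigma^nL\to.
\end{equation}
By hypothesis $L\in\Db(R)$, and hence $Y_n\in\Db(R)$.
Remark \ref{facts}(2) shows that the $i$th Betti number of $\Sigma^{n-1}Z_n$ is
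$$
\sigma_i(n)=\sum_{a=i-n+1}^{i}\beta_{n-1-i+a}(M)\,\beta_a(N).
$$
The long exact sequence obtained from \eqref{triangle} by applying $k\tensor_R-$ yields
\begin{equation}\label{sandwich}
\sigma_i(n)-\beta_{i+1-n}(L)\le\beta_i(Y_n)\le\sigma_i(n)+\beta_{i-n}(L).
\end{equation}

We check that the family $(Y_n)_{n\in\Lambda}$ is limited.
As $\Omega^nM$ is a module, $\sup Y_n\le\sup N$.
We also have $\inf\Sigma^{n-1}Z_n\ge\inf N$ and $\inf\Sigma^nL\ge\inf L$, so that $\inf Y_n\ge\min\{\inf N,\inf L\}$ by \eqref{triangle}.
Thus the homology of all the $Y_n$ lies in a fixed finite range of degrees.
Finally, \eqref{sandwich} gives $\beta_i(Y_n)\le BS_i+\sum_{a\le i}\beta_a(L)$, a bound that is independent of $n$ and nondecreasing in $i$.

Next fix $i$ and let $n$ be large.
Then $\beta_{i+1-n}(L)=0$ and $i-n+1\le\inf N$.
Moreover $n-1-i+a\ge\sup M$ for all $a\ge\inf N$, and for these $a$ we get $\beta_{n-1-i+a}(M)\ge1$, since $\pd_RM=\infty$.
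It follows from \eqref{smooth} and \eqref{sandwich} that
\begin{equation}\label{lower}
b_i(Y_n)\ge\beta_i(Y_n)\ge\sigma_i(n)\ge S_i\quad\text{for each fixed $i$ and all $n\gg0$.}
\end{equation}

Consider the sets
$$
U(i,S_i-1)=\{n\in\Lambda\mid b_i(Y_n)<S_i\},\qquad i\in\mathbb{Z}.
$$
Each of them is finite, by \eqref{lower}.
By Proposition \ref{compact} their union is finite as well.
Since $\Lambda$ is infinite, we can choose $n\in\Lambda$ outside this union.
For this $n$ and every integer $i$, we obtain from \eqref{smooth} and \eqref{sandwich} that
$$
S_i\le b_i(Y_n)\le2^eB\sum_{a=i-n-e}^{i}\bigl(\beta_a(N)+\beta_a(L)\bigr).
$$
So we can take $c=2^eB$ and $w=n+e$.
\end{proof}

The Betti numbers of $L$ cannot be omitted from the inequality.

\begin{eg}
Let $R=k[x,y]/(x^2,y^2)$, $M=R/(x)$ and $N=R/(y)$.
Then $\beta_a(M)=\beta_a(N)=1$ for all $a\ge0$, and $L=\RHom_R(M,N)\simeq k$.
For $i\ge0$ we have $\sum_{a\le i}\beta_a(N)=i+1=\beta_i(L)$.
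Thus the two sides in Theorem \ref{c} have the same order of growth.
\end{eg}

For $L,N\in\Db(R)$, let us say that $L$ is \emph{dominated} by $N$ if there are positive integers $c$ and $w$ with $\beta_i(L)\le c\sum_{|a-i|\le w}\beta_a(N)$ for all $i\gg0$.

\begin{cor}\label{expo}
Let $M$, $N$ and $L$ be as in Theorem \ref{c}, with $N\not\simeq0$.
If $L$ is dominated by $N$, then the Betti numbers of $N$ grow exponentially.
\end{cor}

\begin{proof}
Put $S_i=\sum_{a\le i}\beta_a(N)$.
By Theorem \ref{c} and the hypothesis, followed by Lemma \ref{backward}, there are positive integers $c_1,c_2,v$ such that
$$
S_i\le c_1\sum_{|a-i|\le v}\beta_a(N)\le c_2\,\beta_{i+v}(N)\quad\text{for all }i\gg0.
$$
Hence $S_{i+v}\ge S_i+\beta_{i+v}(N)\ge(1+1/c_2)S_i$ for $i\gg0$.
Since $S_i>0$ for $i\ge\inf N$, the sequence $(S_i)$ grows exponentially.
So does $(\beta_i(N))$, because $\beta_{i+v}(N)\ge S_i/c_2$.
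\end{proof}

In particular, modules with bounded Betti numbers have a restricted form of the test property studied in \cite{CDT}.

\begin{cor}
Let $M$ be an $R$-module of infinite projective dimension with bounded Betti numbers, and let $N$ be an $R$-module with $\Ext_R^{\gg0}(M,N)=0$.
If $\RHom_R(M,N)$ has bounded Betti numbers, then either $\pd_RN<\infty$ or the Betti numbers of $N$ grow exponentially.
\end{cor}

\begin{proof}
If $\pd_RN=\infty$, then $\beta_a(N)\ge1$ for all $a\ge0$, so $\RHom_R(M,N)$ is dominated by $N$.
Now apply Corollary \ref{expo}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Semidualizing complexes and Bass numbers}

In this section we prove the remaining results of the introduction.
For $X\in\Db(R)$ we denote by $\thick X$ the smallest full subcategory of $\Db(R)$ that contains $X$ and is closed under shifts, mapping cones and direct summands.

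\begin{thm}\label{semidual}
Let $C$ be a semidualizing complex.
\begin{enumerate}[\rm(i)]
\item
Assume that $\thick(R\oplus C)$ contains a complex of infinite projective dimension whose Betti numbers do not tend to infinity.
Then the Betti numbers of $C$ grow exponentially.
\item
If $C$ is not isomorphic to a shift of $R$, then $\lim_{n\to\infty}\beta_n(C)=\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Consider the complexes $M\in\Db(R)$ such that $\RHom_R(M,C)$ lies in $\Db(R)$ and is dominated by $C$.
They form a subcategory closed under shifts, mapping cones and direct summands, since Betti numbers are subadditive on exact triangles.
It contains $R$ and $C$, as $\RHom_R(R,C)\simeq C$ and $\RHom_R(C,C)\simeq R$.
Hence it contains $\thick(R\oplus C)$, and the assertion follows from Corollary \ref{expo} with $N=C$.

(ii) Suppose that $\beta_n(C)$ does not tend to infinity.
If $\pd_RC=\infty$, then (i) applies, and shows that $\beta_n(C)$ grows exponentially, a contradiction.
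Thus $\pd_RC<\infty$, and Remark \ref{facts}(2) gives
$$
1=\sum_i\beta_i(\RHom_R(C,C))=\Bigl(\sum_j\beta_j(C)\Bigr)^2.
$$
So the minimal free resolution of $C$ is a shift of $R$.
\end{proof}

To pass to Bass numbers we use a dualizing complex, as in \cite[3.2]{CDT}.
Assume that $R$ is complete.
By \cite[Chapter V]{Ha} there is a semidualizing complex $D$ of finite injective dimension with $\RHom_R(k,D)\simeq k$.
The functor $(-)^\dagger=\RHom_R(-,D)$ is an $R$-linear duality on $\Db(R)$, with $X^{\dagger\dagger}\simeq X$.
By adjunction,
$$
\RHom_R(k,X)\simeq\RHom_R(k\tensor_RX^\dagger,D)\simeq\Hom_k(k\tensor_RX^\dagger,k).
$$
Consequently
\begin{equation}\label{dual}
\mu^n(X)=\beta_n(X^\dagger)\quad\text{for all }X\in\Db(R),\qquad\text{and in particular}\qquad\mu^n(R)=\beta_n(D).
\end{equation}

\begin{proof}[Proof of Theorems \ref{a} and \ref{d}]
Completion changes neither the Bass numbers nor the Gorenstein property, so we may assume that $R$ is complete.
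If $R$ is not Gorenstein, then $D$ is not a shift of $R$, and $\mu^n(R)=\beta_n(D)$ tends to infinity by Theorem \ref{semidual}(ii).
This proves Theorem \ref{a}.
Theorem \ref{d} follows from \eqref{dual} and Theorem \ref{dichotomy}, applied to $X$ and to $X^\dagger$.
\end{proof}

Foxby \cite[4.4]{Fo} proved that $R$ is Gorenstein if some nonzero module has both finite projective dimension and finite injective dimension.
An extension to Gorenstein homological dimensions was recently given by Kimura \cite{Ki}.
We extend Foxby's theorem in a different direction: either one of the two resolutions may be allowed to be infinite.

\begin{cor}
The ring $R$ is Gorenstein if there is a nonzero $R$-module $M$ satisfying one of the following conditions.
\begin{enumerate}[\rm(i)]
\item $\pd_RM<\infty$, and the sequence $(\mu^n(M))_{n\ge0}$ has a bounded subsequence.
\item $\id_RM<\infty$, and the sequence $(\beta_n(M))_{n\ge0}$ has a bounded subsequence.
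\end{enumerate}
\end{cor}

\begin{proof}
We may assume that $R$ is complete.
Put $X=M$ in case (i), and $X=M^\dagger$ in case (ii).
In both cases \eqref{dual} shows that $\pd_RX<\infty$ and that $\beta_n(X^\dagger)$ does not tend to infinity.
Choose $j$ with $\beta_j(X)\ne0$.
By Remark \ref{facts}(2) we have $\beta_n(X^\dagger)\ge\beta_{n+j}(D)=\mu^{n+j}(R)$ for all $n$.
Hence $R$ is Gorenstein by Theorem \ref{a}.
\end{proof}

Under the hypothesis of the next corollary, Sather-Wagstaff \cite{SW} obtained a linear lower bound for the Bass numbers of $R$.
We find that linear growth cannot occur.

\begin{cor}
If $R$ has a semidualizing complex $C$ with $\pd_RC=\id_RC=\infty$, then $\lim_{n\to\infty}\mu^n(R)/n=\infty$.
\end{cor}

\begin{proof}
We may again assume that $R$ is complete.
The complex $C^\dagger$ is semidualizing, since $(-)^\dagger$ is an $R$-linear duality, and $\pd_RC^\dagger=\infty$ by \eqref{dual}.
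By Theorem \ref{semidual}(ii), both $\beta_n(C)$ and $\beta_n(C^\dagger)$ tend to infinity.
The evaluation isomorphism $X\tensor_RY^\dagger\simeq\RHom_R(X,Y)^\dagger$, valid for $X,Y\in\Db(R)$ \cite[A.4.24]{Ch}, gives $C\tensor_RC^\dagger\simeq D$.
Hence $\mu^n(R)=\sum_j\beta_j(C)\beta_{n-j}(C^\dagger)$.
Given $t>0$, choose $j_0$ such that $\beta_j(C)\ge t$ and $\beta_j(C^\dagger)\ge t$ for all $j\ge j_0$.
Then $\mu^n(R)\ge t^2(n-2j_0+1)$ for all $n\ge2j_0$, and the assertion follows.
\end{proof}

\begin{rmk}\label{limits}
Let $R$ be a complete local ring that is not Gorenstein.
By Theorem \ref{semidual}(i), the Bass numbers of $R$ grow exponentially as soon as $\thick(R\oplus D)$ contains one complex of infinite projective dimension with bounded Betti numbers.
To answer Question \ref{huneke}(2), it would therefore suffice to construct such a complex from a polynomial bound on $\mu^n(R)$.
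We do not know how to do this.
The proof of Theorem \ref{c} does not apply directly to $D$, because syzygies with unbounded Betti numbers do not form a limited family.
\end{rmk}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
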